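\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,array,enumerate}
\usepackage{hyperref}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
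\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title[Howe duality for real $\mathbf G_2$]{Howe duality in exceptional theta correspondences for real $\mathbf G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal representation of the split real group of type $\bfE_n$ defines a correspondence between representations of the split group $\mathbf G_2$ and representations of its centralizer. For $n=6,7$ we prove Howe duality for all irreducible Harish-Chandra modules. For $n=8$ we prove that Howe duality holds at an infinitesimal character if and only if that character lies off an explicit curve, and we determine the spherical representations for which it fails.
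\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the automorphism group of the split real Lie algebra of type $\bfE_6$, $\bfE_7$ or $\bfE_8$. It contains a dual pair $G\times G'$ in which $G$ is the split group of type $\mathbf G_2$ and $G'$ is, respectively,
\[
\SL_3(\bbR)\rtimes\bbZ/2\bbZ,\qquad \mathrm{PGSp}_6(\bbR),\qquad \mathrm F_{4,4}.
\]
Write $\fg,\fg'$ for the complexified Lie algebras, $K,K'$ for maximal compact subgroups, and $\V$ for the Harish-Chandra module of the minimal representation, with spherical vector $v_0$. If $\pi$ is an irreducible $(\fg,K)$-module, the maximal $\pi$-isotypic quotient of $\V$ has the form $\pi\otimes\Theta(\pi)$. One defines $\Theta(\pi')$ for an irreducible $(\fg',K')$-module $\pi'$ in the same way. We say that \emph{Howe duality}, or strong duality, holds at an infinitesimal character $\lambda$ of $\fg$ if the following is true. Whenever $\pi\otimes\pi'$ is a quotient of $\V$ and $\pi$ has infinitesimal character $\lambda$, the modules $\Theta(\pi)$ and $\Theta(\pi')$ have finite length, and their maximal semisimple quotients are $\pi'$ and $\pi$.

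The matching of infinitesimal characters was found in \cite{HPS} and \cite{Li}. Loke and Savin \cite{LS19} proved strong duality for spherical representations in $\bfE_6$ and $\bfE_7$, by showing that $U(\fg)v_0=\V^{K'}$ and $U(\fg')v_0=\V^K$. In $\bfE_8$ they obtained the first identity and left the second open. Recently they showed that all the lifts have finite length \cite{LS26}. Savin has settled the duality question for the split real pairs in which one member is a long root $\SL_2$ \cite{Sa26a}, and for $\mathrm{PGL}_2\times\mathrm F_{4,4}$ \cite{Sa26b}. In the latter case exactly one lift has two irreducible quotients. Over $p$-adic fields, Howe duality for our pairs in $\bfE_6$ and $\bfE_7$ is a theorem of Gan and Savin \cite{GS}.

In this paper we drop the assumption that the representations are spherical, and decide the question for all three pairs. \emph{In $\bfE_6$ and $\bfE_7$ Howe duality holds for all irreducible representations. In $\bfE_8$ it holds at $\lambda$ if and only if}
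\[
\Delta(\lambda)=\prod_{\alpha>0\ \mathrm{long}}\bigl(\langle\lambda,\alpha^\vee\rangle^2-1\bigr)\neq0,
\]
see Theorems \ref{T:main} and \ref{T:converse}. We also settle the case left open in \cite{LS19}, see Theorem \ref{T:spherical}. The identity $U(\fg')v_0=\V^K$ is false in $\bfE_8$. Every spherical representation $S_\lambda$ of $G$ does correspond to a spherical representation of $G'$, but $\Theta(S_\lambda)$ has a second irreducible quotient precisely when $\Delta(\lambda)=0$ and $S_\lambda$ is not the trivial representation. We do not determine in general which non-spherical representations have a non-zero lift.

\smallskip

Here is an outline of the proof. Its framework is Howe's method of joint harmonics \cite{Ho}, in the form of the ping-pong of $K$-types used in \cite{Sa26a,Sa26b}. Let $\fg=\fk\oplus\fp$ and $\fg'=\fk'\oplus\fp'$ be the Cartan decompositions. The graded module $R$ of $\V$ is a commutative ring. As in those papers, generators of $\V$ over $\fg$ and over $\fg'$ are given by $R/(\fp)$ and $R/(\fp')$. We do not compute these two quotients. Instead we prove an identity, Proposition \ref{P:casimir}, which compares the Casimir eigenvalues $c(\tau)$ and $c'(\tau')$ of a $K\times K'$-type $\tau\otimes\tau'$ of degree $n$. For a constant $\beta$, equal to $-3/2$, $0$, $3$ in the three cases, it gives
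\[
c'(\tau')\geq c(\tau)+\beta n\ \text{ on } R/(\fp),\qquad c'(\tau')\leq c(\tau)+\beta n\ \text{ on } R/(\fp'),
\]
with equality only on joint harmonics. In $\bfE_7$ this is nearly all that is needed. In the other two cases one must also bound the degree.

The last three sections contain the computations. In $\bfE_8$ there are additional joint harmonics, which come from two quadratic elements of the enveloping algebra. Using a determinant of Parthasarathy, Ranga Rao and Varadarajan, we show that these become redundant when $\Delta$ is inverted. We then show that they produce a second quotient when $\Delta=0$.

\smallskip

As in \cite{LS19}, the component group of $G'$ matters. For non-spherical representations we need it in $\bfE_7$ as well, because the $K'$-types paired with $K$-types by the joint harmonics are in general reducible under the maximal compact subgroup of $\Sp_6(\bbR)$.

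\section{Geometry of the dual pairs}

\subsection{}
Let $\mathbb O$ be the split octonion algebra, and let $J$ be the Jordan algebra of hermitian $3\times3$ matrices over the split composition algebra of dimension $2$, $4$ or $8$. Then $G=\mathrm{Aut}(\mathbb O)$ and $G'=\mathrm{Aut}(J)$. From now on all vector spaces are complexified. Let $E\subset\mathbb O$ and $J_0\subset J$ be the subspaces of trace zero. By the Tits construction, the Lie algebra of $H$ is
\[
\fh=\fg\oplus\fg'\oplus\fm,\qquad \fm=E\otimes J_0 .
\]
The groups $K$ and $K'$ are the centralizers of involutions $\theta\in G$ and $\theta'\in G'$. Their $+1$ and $-1$ eigenspaces give decompositions $E=E_3\oplus E_4$ and $J_0=J^+\oplus J^-$, where $E_3$ consists of the imaginary quaternions. In the case $\bfE_6$ we have $J=M_3$, and $\theta'$ is the transposition. The product $\theta\theta'$ is a Cartan involution of $\fh=\fk_H\oplus\fp_H$, and
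\[
\fp_H=\fp\oplus\fp'\oplus\fm_4\oplus\fm_3,\qquad \fm_4=E_4\otimes J^+,\quad \fm_3=E_3\otimes J^- .
\]

\subsection{} \label{S:tables}
Normalize the invariant form $(\cdot,\cdot)$ on $\fh$ so that roots have square length $2$. For a subalgebra $\mathfrak l$ let $\Omega_{\mathfrak l}$ be the sum of the squares of an orthonormal basis. Put
\[
C=\tfrac32\Omega_\fg,\quad C'=\Omega_{\fg'},\qquad c=\tfrac32\Omega_\fk,\quad c'=\Omega_{\fk'}.
\]
We have $K=\SU_{2,l}\times_2\SU_{2,s}$, where the factors belong to a long and a short root. Its types are the pairs $(l,s)$ of highest weights with $l\equiv s\pmod 2$, and
\[
c(l,s)=\tfrac34l(l+2)+\tfrac14s(s+2),\qquad \fp=(1,3),\quad E_4=(1,1),\quad E_3=(0,2).
\]
Define the \emph{degree} of $\tau=(l,s)$ to be $|\tau|=\max(l,(l+s)/2)$. It is subadditive under tensor products, and $|E_3|=|E_4|=1$.

The data for $K'$ are in the next table. In $\bfE_6$, $j^\pm$ is the type of dimension $2j+1$ on which $\theta'$ acts by $\pm1$. In $\bfE_7$, the outer element of $K'$ takes a highest weight to its dual, and a dagger denotes the sum of a representation and its dual.
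{\small
\[
\begin{array}{c||c|c|c}
 &\bfE_6&\bfE_7&\bfE_8\\ \hline
K'&\SO_3\times\langle\theta'\rangle&(\mathrm U_3/\pm1)\rtimes\bbZ/2\bbZ&\Sp_6\times_2\SU_2\\
\text{type}&j^\pm&(x_1,x_2,x_3)&(x_1,x_2,x_3;x_4)\\
c'&\frac14j(j+1)&\frac12\sum x_i^2+x_1-x_3&\frac12\sum x_i^2+3x_1+2x_2+x_3+x_4\\
\fp'&2^-&(2,0,0)^\dagger&(1,1,1;1)\\
J^+&2^+&(1,0,-1)&(1,1,0;0)\\
J^-&1^-&(1,1,0)^\dagger&(1,0,0;1)\\
\wedge^2J^+&3^++1^+&(2,-1,-1)^\dagger+(1,0,-1)&(2,1,1;0)+(2,0,0;0)\\
\beta&-3/2&0&3
\end{array}
\]}

We often denote finite dimensional representations of $G$ and $G'$ by their dimensions. We have
\[
S^2E=1+27,\quad \wedge^2E=7+14,\quad \fg\otimes E=7+27+64,\quad S^2\fg=1+27+77,
\]
and $C=6,12,14$ on $7,14,27$. On the other side,
\[
S^2J_0=1+J_0+J_{2},\qquad \wedge^2J_0=\fg'+J_{1,1}.
\]
In the three cases $C'(J_0)=3,6,12$ and $C'(\fg')=3,8,18$. Moreover $C'(J_2)=2C'(J_0)+2$ and $C'(J_{1,1})=2C'(J_0)$. In $\bfE_6$, $J_2=27$ and $J_{1,1}=10+\overline{10}$. In $\bfE_8$, $J_2=324$, $J_{1,1}=273$, and
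\begin{equation}\label{E:F4}
\begin{gathered}
\fg'\otimes J_0=26+273+1053,\qquad \wedge^3J_0=273+1053+1274,\\
S^3J_0=1+26+273+324+2652,
\end{gathered}
\end{equation}
where $C'=24,32,36$ on the three summands of $\wedge^3J_0$.

Let $\pr$ and $\pr'$ be the projections of $\fh$ onto $\fg$ and $\fg'$, and put $q=2\pr'-3\pr$. The values listed above give
\begin{equation}\label{E:onebody}
c'-c=\beta+(2+\tfrac\beta3)q\ \text{ on }\fp_H,\qquad C'-C=2\beta+(4+\tfrac{2\beta}3)q\ \text{ on }\fh .
\end{equation}

\subsection{}
Let $\cO\subset\fh$ be the minimal nilpotent orbit. For $x\in\cO$ and $y\in\fh$ we have $[x,[x,y]]=-2(x,y)x$, so
\begin{equation}\label{E:orbit}
([x,y],[x,y])=2(x,y)^2 .
\end{equation}
Write $x=x_\fg+x_{\fg'}+x_\fm$, and sum \eqref{E:orbit} over an orthonormal basis of $\fg$. The result is $-8(x_\fg,x_\fg)-4(x_\fm,x_\fm)=2(x_\fg,x_\fg)$. Since $(x,x)=0$, we obtain the following.

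\begin{lemma}\label{L:quadric}
If $x\in\cO$ then $(x_\fm,x_\fm)=-\frac52(x_\fg,x_\fg)$ and $(x_{\fg'},x_{\fg'})=\frac32(x_\fg,x_\fg)$. In particular $(qx,x)=0$. \qed
\end{lemma}

\section{Minimal representations}

\subsection{}
The module $\V$ is irreducible and spherical. Its infinitesimal character is $\rho_H$ minus the fundamental weight of the branch vertex. Hence every automorphism of $\fh$ in $K\times K'$ is implemented on $\V$ by a unique operator fixing $v_0$. This defines the action of $K\times K'$.

Let $\bbA=U(\fh)/\mathrm{Ann}\,\V$. Filter $\bbA$ by degree, and $\V$ by $\V_{\leq n}=\bbA_{\leq n}v_0$. The associated graded objects are the coordinate rings
\[
\cR=\mathrm{gr}\,\bbA=\bbC[\overline\cO],\qquad R=\mathrm{gr}\,\V=\bbC[\overline\cO\cap\fp_H]
\]
of irreducible cones. These are results of Garfinkle and of Brylinski and Kostant \cite{BK}, see \cite[Sections 3 and 4]{LS26}. We identify $R_n$ with the corresponding $K_H$-type of $\V$.

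By \cite{HPS} and \cite{Li}, the algebras $Z(\fg)$ and $U(\fg')^{G'}$ have the same image $Z$ in $\bbA$. We write an infinitesimal character of $\fg$ as $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ with $\sum\lambda_i=0$, where the $\pm\lambda_i$ are its values on the coroots of the long roots. Thus
\[
\Delta=\prod_i(\lambda_i^2-1),\qquad C=\tfrac12\sum_i\lambda_i^2-7,\qquad \rho=(1,2,-3),
\]
and the short roots are the permutations of $(0,1,-1)$. In $\bfE_8$ the matching infinitesimal character of $\fg'$ is, in the usual coordinates for $\mathbf F_4$,
\begin{equation}\label{E:inf}
\Lambda=\tfrac12(\lambda_2-\lambda_3,\ \lambda_1+2,\ \lambda_1,\ \lambda_1-2).
\end{equation}

\subsection{}
Let $\langle x,y\rangle=(x,y^*)$ be the positive hermitian form on $\fh$, where $y\mapsto-y^*$ is the conjugation with respect to the compact form. We identify $\cR_n$ with the orthogonal complement of the ideal of $\cO$ in $S^n\fh$. This is the span of the tensors $x^{\otimes n}$ with $x\in\cO$. In the same way $R_n$ is the span of the $x^{\otimes n}$ with $x\in\cO\cap\fp_H$, so $R_n\subset\cR_n\cap S^n\fp_H$. A \emph{pair} of a symmetric tensor is a $2$-tensor obtained by contracting all but two of its slots with linear functionals. Pairs of elements of $\cR_n$ lie in $\cR_2$.

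For a unit vector $v\in\cR_n$ put
\[
N=n\|\pr_1v\|^2,\qquad N'=n\|\pr'_1v\|^2,
\]
where the subscript indicates the slot. We call $v$ \emph{$\fg$-harmonic} if $N=0$, \emph{$\fg'$-harmonic} if $N'=0$, and \emph{jointly harmonic} if both hold. The $\fg$-harmonic tensors in $\cR$, respectively $R$, form the orthogonal complement of the ideal $(\fg)$, respectively $(\fp)$. The same holds for $\fg'$.

\begin{prop}\label{P:casimir}
Let $v\in\cR_n$ be a unit vector.
\begin{enumerate}[(i)]
\item If $v$ is isotypic for $G\times G'$, then the eigenvalues of $C$ and $C'$ on $v$ satisfy
\[
C'-C-2\beta n=(n+3+\tfrac{2\beta}3)(2N'-3N).
\]
\item If $v\in S^n\fp_H$ has $K\times K'$-type $\tau\otimes\tau'$, then
\[
c'(\tau')-c(\tau)-\beta n=(n+1+\tfrac\beta3)(2N'-3N).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $T_a$ and $T'_b$ be orthonormal bases of $\fg$ and $\fg'$. Consider the operators $t=\frac32\sum T_a\otimes T_a$ and $t'=\sum T'_b\otimes T'_b$ on $\fh\otimes\fh$. Let $x\in\cO$ be a unit vector and $h=[x,x^*]$. The compact form acts transitively on unit vectors of $\cO$, so $(x,h,x^*)$ is a root $\mathfrak{sl}_2$-triple. By Lemma \ref{L:quadric} the form $(qy,y)$ vanishes on the nilpotent cone of this $\mathfrak{sl}_2$, so it is proportional there to $(y,y)$. Hence $(qh,h)=2(qx,x^*)$. Since $\langle[T,x],x\rangle=(T,h)$ for all $T$, we get
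\[
\langle(t'-t)(x\otimes x),x\otimes x\rangle=\tfrac12(qh,h)=\langle q_1(x\otimes x),x\otimes x\rangle .
\]
The function $\langle(t'-t-q_1)(x\otimes x),y\otimes y\rangle$ on $\cO\times\cO$ is holomorphic in $x$, antiholomorphic in $y$, and zero on the diagonal. It is therefore zero. Thus $t'-t$ and $q_1$ define the same hermitian form on $\cR_2$. Since $v$ is symmetric and lies in $\cR_2\otimes\fh^{\otimes(n-2)}$,
\[
\langle(C'-C)v,v\rangle=n\langle(C'-C)_1v,v\rangle+n(n-1)\langle q_1v,v\rangle .
\]
Now (i) follows from \eqref{E:onebody}, because $n\langle q_1v,v\rangle=2N'-3N$.

The terms of $t$ and $t'$ coming from $\fp$ and $\fp'$ map $\fp_H\otimes\fp_H$ to $\fk_H\otimes\fk_H$. They do not contribute to the hermitian form if $v\in S^n\fp_H$. So the last display also holds with $c'-c$ in place of $C'-C$, and this gives (ii).
\end{proof}

In $\bfE_8$ let $\cS=(1\otimes26)\oplus(7\otimes52)\subset S^2\fm$. In the other two cases let $\cS=0$.

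\begin{cor}\label{C:two}
\begin{enumerate}[(i)]
\item The jointly harmonic tensors in $\cR_2$ lie in $(27\otimes J_2)\oplus(14\otimes J_{1,1})\oplus\cS$.
\item In $\bfE_8$, the summands $1\otimes1$, $1\otimes324$, $7\otimes273$ of $S^2\fm$ and the summand $7\otimes26$ of $\fg\fm$ map into the ideal $(\fg')$ of $\cR$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $S^2\fm=(S^2E\otimes S^2J_0)\oplus(\wedge^2E\otimes\wedge^2J_0)$. A jointly harmonic summand satisfies $C'=C+4\beta$. By Section \ref{S:tables} the solutions are the listed ones and, in $\bfE_7$, the summand $1\otimes1$. By Lemma \ref{L:quadric}, $1\otimes1$ maps into both $(\fg)$ and $(\fg')$ in all three cases. This proves (i).

A $\fg'$-harmonic tensor of type $1\otimes324$ or $7\otimes273$ lies in $S^2\fm$, so it vanishes by (i). One of type $7\otimes26$ lies in $\fg\fm$, so it has $N=1$. This contradicts Proposition \ref{P:casimir}(i).
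\end{proof}

\section{Main Results}

\subsection{}
We map $\cS$ to $R_2$ by restricting functions. Let $\cH$ and $\cH'$ be the orthogonal complements in $R$ of the ideals $(\fp)$ and $(\fp',\cS)$, and let $\cJ=\cH\cap\cH'$. Induction on the filtration shows that $\V=U(\fg)\cH$ in all cases, and that $\V=U(\fg')\cH'$ in $\bfE_6$ and $\bfE_7$.

Put $d(\tau)=c(\tau)$ in $\bfE_6$ and $\bfE_7$, and $d(\tau)=c(\tau)+3|\tau|$ in $\bfE_8$. Order the $K$-types $\tau=(l,s)$ lexicographically by $(d(\tau),l)$. This is a well-ordering, which we denote by $\prec$. The next two propositions are proved in Section \ref{S:harmonic}, and the third in Section \ref{S:covariants}.

\begin{prop}\label{P:joint}
There is a set $\Sigma$ of $K$-types and an injection $\tau\mapsto\tau'$ of $\Sigma$ into the set of $K'$-types such that $\cJ=\bigoplus_{\tau\in\Sigma}\tau\otimes\tau'$. The summand $\tau\otimes\tau'$ lies in degree $|\tau|$, and $c'(\tau')=c(\tau)+\beta|\tau|$.
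\end{prop}

\begin{prop}\label{P:triangular}
\begin{enumerate}[(i)]
\item Every type of $\cH'/\cJ$ has the form $\tau\otimes\sigma'$ with $\sigma\in\Sigma$ and $\sigma\prec\tau$.
\item If $\tau\in\Sigma$ and $\sigma\otimes\tau'$ occurs in $\cH/\cJ$, then $\sigma\prec\tau$.
\end{enumerate}
\end{prop}

\begin{prop}\label{P:torsion}
In $\bfE_8$, every element of $\V/U(\fg')\cH'$ is killed by a power of $\Delta$.
\end{prop}

We recall some standard facts, see \cite[Section 3.5]{Wa}. The $(\fg,K)$-module $P(\tau)=U(\fg)\otimes_{U(\fk)}\tau$ is projective and represents the functor $\Hom_K(\tau,\cdot)$. Hence this functor takes values in modules over $\cE(\tau)=\End(P(\tau))^{\mathrm{op}}$. It gives a bijection between the irreducible $(\fg,K)$-modules containing $\tau$ and the simple $\cE(\tau)$-modules, which are finite dimensional. The same holds for $G'$. We write $M[\tau]$ for the $\tau$-isotypic part of a module $M$.

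\begin{thm}\label{T:main}
Howe duality holds at every $\lambda$ in $\bfE_6$ and $\bfE_7$, and at every $\lambda$ with $\Delta(\lambda)\neq0$ in $\bfE_8$. For such $\lambda$, if $\pi\otimes\pi'$ is a quotient of $\V$ and $\tau$ is the least $K$-type of $\pi$, then $\tau\in\Sigma$ and $\pi'$ contains $\tau'$.
\end{thm}

\begin{proof}
Finite length is \cite[Theorem 1.1]{LS26}. We recall the reason. Proposition \ref{P:triangular}(ii) for the trivial type shows that $R^{K'}$ is generated by $\fp$. By Hilbert's theorem every $K\times K'$-isotypic part of $\V$ is then finitely generated over $Z$. So the lifts are admissible and are killed by an ideal of finite codimension in the center. Hence they have finite length.

Let $\V_1=\V$ in $\bfE_6$ and $\bfE_7$. In $\bfE_8$ let $\V_1$ be the largest quotient of $\V$ on which $Z$ acts by $\lambda$. By Proposition \ref{P:torsion}, in all cases $\V_1$ is generated by $\cH$ over $\fg$ and by $\cH'$ over $\fg'$.

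Let $f\colon\V_1\to\pi\otimes\pi'$ be a non-zero homomorphism. Let $\tau$ be the least $K$-type of $\pi$. Since $f$ is non-zero on $\V_1[\tau]$, it is non-zero on $\cH'[\tau]$. By Proposition \ref{P:triangular}(i), $\pi'$ contains $\sigma'$ for some $\sigma\in\Sigma$ with $\sigma\preceq\tau$. Take the least $\sigma\in\Sigma$ such that $\pi'$ contains $\sigma'$. Then $f$ is non-zero on $\cH[\sigma']$, and Proposition \ref{P:triangular}(ii) gives $\tau\preceq\sigma$. Thus $\tau=\sigma$. In particular $\tau$ is determined by $\pi$ alone, and also by $\pi'$ alone.

Let $\V_2$ be the quotient of $\V_1$ by the $\fg\times\fg'$-submodule generated by all $\V_1[\sigma]$ with $\sigma\prec\tau$ and all $\V_1[\sigma']$ with $\sigma\in\Sigma$, $\sigma\prec\tau$. The map $f$ factors through $\V_2$. Put
\[
M=\Hom_{K\times K'}(\tau\otimes\tau',\V_2),
\]
and let $h\in M$ be given by the summand $\tau\otimes\tau'$ of $\cJ$. By Proposition \ref{P:triangular}, $h$ generates $\V_2[\tau]$ over $\fg'$ and $\V_2[\tau']$ over $\fg$. Hence
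\[
M=\cE(\tau')h=\cE(\tau)h .
\]
The two actions commute, so an element of $\cE(\tau')$ which kills $h$ kills $M$. Therefore $M$ is identified with a quotient algebra $A$ of $\cE(\tau')$. Here $\cE(\tau')$ acts by left multiplications, and $\cE(\tau)$ maps onto the algebra of right multiplications.

The map $f$ is determined by the induced surjection $A\to L\otimes L'$, where $L=\Hom_K(\tau,\pi)$ and $L'=\Hom_{K'}(\tau',\pi')$. So $L$ is a simple right $A$-module and $L'$ is a simple left $A$-module. The image of $1$ is a non-zero homomorphism $L^*\to L'$ of $A$-modules. By Schur's lemma it is an isomorphism, unique up to a scalar. Thus each of $\pi$ and $\pi'$ determines the other, and $f$ is unique up to a scalar.
\end{proof}

\subsection{}
Now let $H$ be of type $\bfE_8$. Let $S_\lambda$ and $S^+_\Lambda$ be the irreducible spherical modules of $G$ and $G'$, where $\Lambda$ is given by \eqref{E:inf}. The following two theorems are proved in Section \ref{S:failure}.

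\begin{thm}\label{T:spherical}
For every $\lambda$, the module $S_\lambda\otimes S_\Lambda^+$ is a quotient of $\V$. If $\Delta(\lambda)\neq0$, or if $S_\lambda$ is the trivial representation, the maximal semisimple quotient of $\Theta(S_\lambda)$ is $S_\Lambda^+$. In all other cases it is $S_\Lambda^+\oplus S_\Lambda^-$, where $S^-_\Lambda$ is irreducible, is not spherical, and contains the type $J^+$. In particular $U(\fg')v_0\neq\V^K$.
\end{thm}

The same type $J^+$ is responsible for the exceptional lift in \cite{Sa26b}.

\begin{thm}\label{T:converse}
If $\Delta(\lambda)=0$, there is an irreducible $(\fg,K)$-module $\pi$ with infinitesimal character $\lambda$ such that $\Theta(\pi)$ has two non-isomorphic irreducible quotients.
\end{thm}

\section{Harmonic tensors}\label{S:harmonic}

In this section we prove Propositions \ref{P:joint} and \ref{P:triangular}. The method is to read off the symmetries of a tensor from those of its pairs.

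\subsection{}
The subspace $27+14$ of $E\otimes E$ is the kernel of octonion multiplication.

\begin{lemma}\label{L:null}
Let $v\in S^n(\fm_4\oplus\fm_3)$ be a non-zero tensor of $K$-type $\tau$ whose pairs lie in $(27+14)\otimes J_0\otimes J_0$. Write $\tau=(a,a+2b)$ or $\tau=(a+2b,a)$ with $a,b\geq0$, and put $L=J^-$ or $L=\wedge^2J^+$ accordingly. Then $n=|\tau|$, and the space of such tensors embeds in $\tau\otimes S^aJ^+\otimes S^bL$.
\end{lemma}

\begin{proof}
The condition involves only the factors $E$, while the factors $J_0$ separate $\fm_4$ from $\fm_3$. So we may assume that $v\in S^i\fm_4\otimes S^k\fm_3$. The kernels of multiplication on $E_4\otimes E_4$, $E_4\otimes E_3$ and $E_3\otimes E_3$ are $(2,2)+(2,0)$, $(1,3)$ and $(0,4)$. Write $E_4=\bbC^2_l\otimes\bbC^2_s$ and $E_3=S^2\bbC^2_s$. Then $v$ is symmetric in all indices from $\bbC_l^2$.

If $k>0$, it is also symmetric in all indices from $\bbC^2_s$. Hence $v\in(i,i+2k)\otimes S^iJ^+\otimes S^kJ^-$. If $k=0$, then $v\in S^n\bbC^2_l\otimes S^n(\bbC^2_s\otimes J^+)$. By the Cauchy formula $\tau=(a+2b,a)$ with $a+2b=n$, and the multiplicity space is the Schur functor of $J^+$ of shape $(a+b,b)$. This embeds in $S^aJ^+\otimes S^b(\wedge^2J^+)$.
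\end{proof}

\begin{proof}[Proof of Proposition \ref{P:joint}]
By Corollary \ref{C:two}(i), the lemma applies to $\cJ[\tau]$. By Proposition \ref{P:casimir}(ii), $c'$ acts on it by $c(\tau)+\beta|\tau|$.

Let $\mu$ be the highest weight of $J^+$, and let $\nu$ be the first weight listed for $L$ in Section \ref{S:tables}. On dominant weights $c'$ is strictly convex, and strictly increasing for the dominance order. Hence its maximum on $S^aJ^+\otimes S^bL$ is attained only on the component of highest weight $a\mu+b\nu$ and, in $\bfE_7$, on its dual. These have multiplicity one. We have
\begin{align*}
c(a,a+2b)&=a^2+ab+b^2+2a+b,\\
c(a+2b,a)&=a^2+3ab+3b^2+2a+3b .
\end{align*}
Substitution in the table gives, for both families,
\[
c(\tau)+\beta|\tau|-c'(a\mu+b\nu)=\begin{cases}\frac34b(b-1)&\text{in }\bfE_6,\\ 0&\text{in }\bfE_7\text{ and }\bfE_8.\end{cases}
\]
So only the maximal components can occur, and in $\bfE_6$ only for $b\leq1$. In $\bfE_7$ with $b>0$ the two components are exchanged by $K'$. Hence $\cJ[\tau]$ is zero or equal to $\tau\otimes\tau'$, with $\tau'$ as follows (omit the dagger if $b=0$):
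\[
\begin{array}{c||c|c}
\tau&(a,a+2b)&(a+2b,a)\\ \hline
\bfE_6&(2a+b)^{(-1)^b}&(2a+3b)^+\\
\bfE_7&(a+b,b,-a)^\dagger&(a+2b,-b,-a-b)^\dagger\\
\bfE_8&(a+b,a,0;b)&(a+2b,a+b,b;0)
\end{array}
\]
The table shows that $\tau\mapsto\tau'$ is injective.
\end{proof}

\subsection{}
Next we bound the degrees in the two cases with $\beta\neq0$.

\begin{lemma}\label{L:E8}
In $\bfE_8$, let $v\in R_n$ be a non-zero $\fg'$-harmonic tensor of $K$-type $\tau=(l,s)$.
\begin{enumerate}[(i)]
\item If the component of $v$ in $S^n(\fm_4\oplus\fm_3)$ is zero, then $l>0$ and $|\tau|>n$.
\item If $v\in\cH'$, then $|\tau|\geq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the non-zero component of $v$ with the least number $k$ of factors from $\fp$. Suppose that $k>0$. Contract $v$ with $n-2$ functionals, of which $k-1$ or $k-2$ come from $\fp^*$ and the rest from $\fm^*$. The resulting pair has no component in $S^2\fm$. Its components in $S^2\fg$ and $\fg\fm$ have different $G'$-types, so each lies in $\cR_2$. Therefore Proposition \ref{P:casimir}(ii) applies to the pairs of $u$ in $S^2\fp$, $\fp\fm_4$ and $\fp\fm_3$, with $N=2,1,1$. It gives $c=18,12,11$. These are the values on the Cartan products $(2,6)$, $(2,4)$ and $(1,5)$.

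It follows that $u$ is symmetric in all indices from $\bbC^2_l$, and in all indices from $\bbC^2_s$. Thus $\tau=k(1,3)+a(1,1)+b(0,2)$ with $k+a+b=n$, and $|\tau|=n+k$. This proves (i).

If $k=0$ and $v\in\cH'$, the pairs of $u$ have no component of $G$-type $1$ or $7$, by Corollary \ref{C:two}(ii) and the definition of $\cS$. So $|\tau|=n$ by Lemma \ref{L:null}.
\end{proof}

\begin{lemma}\label{L:E6}
In $\bfE_6$, let $\sigma,\tau\in\Sigma$, and suppose that $\sigma\otimes\tau'$ occurs in $\cH$ in a degree $n>|\sigma|$. Then $\sigma\prec\tau$.
\end{lemma}

\begin{proof}
The possible elements of $\Sigma$ of degree $m$ are
\[
(m-1,m+1)\prec(m,m-2)\prec(m,m),
\]
with $c=m^2+m$, $m^2+m$, $m^2+2m$. They precede those of degree $m+1$. Their partners are $(2m-1)^-$, $(2m-1)^+$ and $(2m)^+$. So if $\tau'=j^\pm$, then $|\tau|=\lceil j/2\rceil$, and $j$ is odd if the sign is $-$. In particular we are done if $j\geq2n-1$.

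Let $v\in\cH$ be a non-zero tensor of the given type and degree. Let $u$ be its non-zero component with the least number $k$ of factors from $\fp'$. Suppose that $k>0$. As in Lemma \ref{L:E8}, now separating components by $G$-types, Proposition \ref{P:casimir}(ii) applies to the pairs of $u$ in $S^2\fp'$, $\fp'\fm_4$ and $\fp'\fm_3$. It gives $c'=7,5,4$, while the largest values of $c'$ on these spaces are $5,5,3$. Hence $u\in\fp'\otimes S^{n-1}\fm_4$, and the pairs in $\fp'\fm_4$ lie in the Cartan product for $\SO_3$. So $j=2n$.

Now let $k=0$. Let $\xi$ be the $S^2\fm$-component of a pair of $v$. The $G$-types $27$ and $14$ do not occur in $\fg'(\fg'+\fm)$, so these parts of $\xi$ are jointly harmonic. By Corollary \ref{C:two}(i) they are killed by matrix multiplication $\mathrm m\colon J_0\otimes J_0\to M_3$. Also $\xi$ has no invariant component, by Lemma \ref{L:quadric}. Thus
\begin{equation}\label{E:mult}
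\mathrm m(\xi)\in(1+7)\otimes M_3\subset E\otimes E\otimes M_3,\qquad \tr\,\mathrm m(\xi)=0 .
\end{equation}
Replace $u$ by its non-zero component in $S^a\fm_4\otimes S^b\fm_3$ with the least $a$. Identify $J^+$ with the traceless symmetric $2$-tensors on $\bbC^3$, and $J^-$ with $\bbC^3$. Then $u$ has $2a+b$ indices from $\bbC^3$. We claim that all contractions of two of these indices vanish.
\begin{itemize}
\item On $J^-\otimes J^-$ the contraction is a multiple of $\tr\,\mathrm m$.
\item On $J^+\otimes J^-$ it is a multiple of $x\otimes y\mapsto xy+yx$. This vanishes because the part of $1+7$ in $(E_4\otimes E_3)\oplus(E_3\otimes E_4)$ is skew-symmetric.
\item On $J^+\otimes J^+$ it is $\mathrm m$. By the minimality of $a$, the relevant $\xi$ lie in $S^2\fm_4$. The contraction vanishes because $(1+7)\cap(E_4\otimes E_4)=0$.
\end{itemize}
Traceless tensors of rank $r$ on $\bbC^3$ have $j=r$ or $j=r-1$, except that $j=0$ also occurs for $r=3$ \cite[Chapter V]{We}. The sign of $\tau'$ is $(-1)^b$, so the exception would give $\tau'=0^-$, which is impossible. Hence $j\geq2a+b-1$. If $b=0$ this says that $j\geq2n-1$. The same follows for $b=1$, since $j$ is then odd.

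Let $b\geq2$, so that $|\tau|\geq a+1$. The map $\mathrm m$ is injective on $J^-\otimes J^-$. So by \eqref{E:mult} the type $(0,4)$ does not occur in any two of the factors $E_3$. Expanding $c$ over pairs of slots, as in Proposition \ref{P:casimir}, gives $c\leq2b-b(b-1)$ on the part of $E_3^{\otimes b}$ involved in $u$. Hence $b\leq 3$. If $b=3$ this part is trivial, so $|\sigma|\leq a<|\tau|$. If $b=2$ its types are $(0,0)$ and $(0,2)$, so $\sigma\preceq(a,a+2)$. In this case $\tau'$ has sign $+$, so $(a,a+2)\prec\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{P:triangular}}
The $S(\fp)$-module $R/(\fp',\cS)\cong\cH'$ is generated by $\cJ$. So a type of $\cH'/\cJ$ in degree $n$ has the form $\tau\otimes\sigma'$ with $\sigma\in\Sigma$ and $|\sigma|\leq n$. It has $N>0$ and $N'=0$, so
\[
c(\sigma)+\beta|\sigma|=c'(\sigma')<c(\tau)+\beta n .
\]
If $\beta\leq0$ this gives $c(\sigma)<c(\tau)$. In $\bfE_8$ it gives $d(\sigma)<d(\tau)$, because $n\leq|\tau|$ by Lemma \ref{L:E8}. This proves (i).

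Let $\sigma\otimes\tau'$ occur in $\cH/\cJ$ in degree $n$. Then $\sigma$ occurs in the degree $n$ part of the ideal of $S(\fp'\oplus\fm_4\oplus\fm_3)$ generated by $\fp'$ and $\cS$. The $K$-types of $\fp'$ have degree $0$, and those of $\cS$ have degree at most $1$. Hence $|\sigma|<n$. Moreover
\[
c(\sigma)+\beta n\leq c'(\tau')=c(\tau)+\beta|\tau| .
\]

\noindent\underline{Case $\bfE_6$}: The $S(\fp')$-module $R/(\fp)$ is generated by $\cJ$, so $\sigma\in\Sigma$. Apply Lemma \ref{L:E6}.

\noindent\underline{Case $\bfE_7$}: Here $\beta=0$, and the inequality is strict since $N'>0$.

\noindent\underline{Case $\bfE_8$}: We have $d(\sigma)<c(\sigma)+3n\leq d(\tau)$. \qed

\section{Two quadratic covariants}\label{S:covariants}

For the rest of the paper $H$ is of type $\bfE_8$. In this section we lift the two summands of $\cS$ to $\bbA$ and prove Proposition \ref{P:torsion}. Let $U'$ be the image of $U(\fg')$ in $\bbA$, so that $Z\subset U'$. By \cite[Proposition 4.3]{LS19} and its proof, the maps $P(1)\to\V^{K'}$ and $S(\fp)\to R^{K'}$ are bijective. Hence $Z\cong Z(\fg)$, and $S(\fg)^G$ embeds in $\cR$. Since $R$ is a domain, $\V$ is torsion free over $Z$. We write $\doteq$ for equality up to a non-zero constant.

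\subsection{}
Choose orthonormal bases $T_a$ of $\fg$, $e_i$ of $E$ and $f_j$ of $J_0$. Here $E$ carries the norm form, and the form on $J_0$ is scaled so that the $m_{ij}=e_i\otimes f_j\in\fm$ are orthonormal. Let $\times$ be the cross product on $E$. Let $\circ\colon S^2J_0\to J_0$ and $\wedge\colon\wedge^2J_0\to\fg'$ be non-zero equivariant maps, extended to $\bbA\otimes J_0$ using the product in $\bbA$. Define $\phi\colon E\to\bbA\otimes J_0$ and $Y$ by
\[
\phi(e_i)=\sum_jm_{ij}\otimes f_j,\qquad Y=\sum_i\phi(e_i)\circ\phi(e_i).
\]
Define $\psi\colon E\to\bbA\otimes\fg'$ by requiring that the $7$-part of $u\otimes v\mapsto\phi(u)\wedge\phi(v)$ is $\psi(u\times v)$. The coefficients of $Y$ and $\psi$ are lifts of the two summands of $\cS$. In inclusions, $Y$ and $\psi$ stand for the spans of their coefficients.

\begin{lemma}\label{L:small}
\begin{enumerate}[(i)]
\item We have $\bbA^{G'}=U(\fg)\cdot1$ and $\bbA[J_0]=U(\fg)\fm+U(\fg)Y$, compatibly with the filtrations.
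\item We have $\bbA^G_{\leq3}\subset U'+U'Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left $U(\fg)$-module $\bbA$ is generated by lifts of the $\fg$-harmonic tensors. These satisfy $C'\geq C+6n$, with equality only if they are jointly harmonic. If $C'=0$ then $n=0$. For the type $J_0$ we have $C'=12$, so either $n=1$, or the tensor lies in $1\otimes26\subset S^2\fm$. This proves (i).

For (ii) we examine the $G$-invariants in $\cR/(\fg')$. There are none in degree $1$. In degree $2$ they come from $Y$, by Lemma \ref{L:quadric} and Corollary \ref{C:two}(ii). In degree $3$, the spaces $S^3\fg$ and $S^2\fg\cdot\fm$ have no $G$-invariants. Those of $\fg\cdot S^2\fm$ lie in the ideal generated by $7\otimes26\subset\fg\fm$, hence in $(\fg')$. So a $\fg'$-harmonic invariant of degree $3$ lies in $(S^3\fm)^G\cong\wedge^3J_0$. It is jointly harmonic, so $C'=18$ on it. By \eqref{E:F4} it is zero.
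\end{proof}

\subsection{}
By Kostant's theorem on generalized exponents \cite{Ko}, $\Hom_G(E,U(\fg))$ is free over $Z(\fg)$ on an element $\omega$ of degree $3$, and $\Hom_{G'}(J_0,U(\fg'))$ is free over $Z(\fg')$ on elements $z_4,z_8$ of degrees $4$ and $8$. For equivariant maps $a,b$ from $J_0$ to $U(\fg')$, or to $\bbA$, put $B(a,b)=\sum_ja(f_j)b(f_j)$. Let $D(a,b)$ be the determinant of the Gram matrix of $a,b$. Put
\[
\delta=\prod_{i<j}\bigl((\lambda_i-\lambda_j)^2-1\bigr).
\]
The first two formulas below are a form of the determinant of \cite{PRV}.

\begin{lemma}\label{L:PRV}
In $Z(\fg)$ we have $\sum_i\omega(e_i)^2\doteq\delta$. In $Z(\fg')$, as functions of an arbitrary infinitesimal character $\Lambda$,
\begin{gather*}
D(z_4,z_8)\doteq\prod_{\alpha\ \mathrm{short}}(\langle\Lambda,\alpha^\vee\rangle-1),\\
B(z_4,z_4)\big|_{\Lambda_4=1/2}\doteq\prod_{\pm}(\pm\Lambda_1\pm\Lambda_2\pm\Lambda_3-\tfrac32).
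\end{gather*}
\end{lemma}

\begin{proof}
Let $F$ be an irreducible finite dimensional $\fg'$-module. By the tensor product formula of \cite{PRV}, the multiplicity of $J_0$ in $\End F$ is the number of short simple roots which are not orthogonal to the highest weight of $F$. The map $U(\fg')\to\End F$ is onto, and the trace form is non-degenerate. So $D(z_4,z_8)$ is non-zero on $F$ exactly when this number is $2$. By Zariski density and Weyl group invariance, $D(z_4,z_8)$ is a non-zero multiple of the displayed product of $24$ factors. Its degree is at most $24$, which proves the formula. The formula for $\omega$ is proved in the same way.

Similarly, $B(z_4,z_4)$ vanishes where both short simple coroots take the value $1$, that is, where $\Lambda_4=\frac12$ and $\Lambda_1-\Lambda_2-\Lambda_3=\frac32$. Its restriction to $\Lambda_4=\frac12$ is invariant under sign changes and has degree at most $8$. So it is a constant times the displayed product. If the constant were zero, $B(z_4,z_4)$ would vanish on $24$ hyperplanes, hence identically. The form $B$ is symmetric, as one sees by taking traces on all $F$. So $-D(z_4,z_8)$ would be a square, which it is not.
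\end{proof}

Let $\cL=\Hom_{G'}(J_0,\bbA^G)$, and define $w\in\cL$ by $w(f_j)=\sum_i\omega(e_i)m_{ij}$. By Lemma \ref{L:small}(i), we have $\cL=ZY+Zw$, compatibly with the filtrations, and $B$ is a $Z$-bilinear form $\cL\times\cL\to Z$.

\begin{prop}\label{P:Y}
The form $B$ on $\cL$ is symmetric, and $D(Y,w)\doteq\delta\prod_i(\lambda_i^2-9)$. After rescaling $z_4$ we have $z_4=w+\ell Y$ with $\ell\in Z$ of degree at most $2$, and
\[
Zz_4+Zz_8=Zz_4+Z\Delta Y .
\]
In particular $\Delta Y\subset U'$.
\end{prop}

\begin{proof}
Up to sign, the values of \eqref{E:inf} on the coroots of the short roots are $\lambda_i-\lambda_j$, $\lambda_i$ and $\lambda_i\pm2$. Hence, in $Z$,
\[
D(z_4,z_8)\doteq\Delta^2\cdot\delta\cdot\prod_i(\lambda_i^2-9).
\]
The elements $\Delta$, $\delta$ and $\prod(\lambda_i^2-9)$ are distinct primes of $Z$, each of degree $6$. Let $M$ be a matrix expressing $z_4,z_8$ in terms of $Y,w$, with entries of the degrees allowed by the filtration. Then $D(z_4,z_8)=(\det M)^2D(Y,w)$, so $\det M$ divides $\Delta$. Since $D(Y,w)$ has degree at most $12$, we must have $\det M\doteq\Delta$. This gives $D(Y,w)$. It also gives $\Delta\cL\subset Zz_4+Zz_8$, and hence the symmetry of $B$.

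Write $z_4=\alpha w+\ell Y$ with $\alpha\in\bbC$. If $\alpha=0$, then $\det M$ is a product of elements of $Z$ of degrees at most $2$ and $4$. This is impossible, so we may take $\alpha=1$. The remaining assertions follow.
\end{proof}

\subsection{}
We turn to $\psi$. Write $\Omega=\Omega_\fg$. Consider the $7\times7$ matrices $\sT$ and $p$ over $\bbA$ with entries
\[
\sT_{ik}=\sum_a(T_ae_k,e_i)T_a,\qquad p_{ik}=\sum_jm_{ij}m_{kj}.
\]

\begin{lemma}\label{L:p}
We have $p=-3\sT^2-19\sT+\frac12\Omega-30$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:small}(i) and equivariance, $p=\alpha_1\sT^2+\alpha_2\Omega+\alpha_3\sT+\alpha_4$ for some constants $\alpha_i$. Evaluate the symbols at $x\in\cO$, and put $y=x_\fg$. On $E$ we have $\tr\,y^2=2(y,y)$ and $\tr\,y^4=(y,y)^2$. Lemma \ref{L:quadric} gives $2\alpha_1+7\alpha_2=-\frac52$. Equation \eqref{E:orbit} reads $\tr(y^2p)=-2(y,y)^2$, so $\alpha_1+2\alpha_2=-2$. Hence $\alpha_1=-3$ and $\alpha_2=\frac12$.

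By invariance of the form, $\sum_j[m_{ij},m_{kj}]=-26\sT_{ik}$. Since $\Omega=8$ on $\fg$, we have $(\sT^2)_{ik}-(\sT^2)_{ki}=-4\sT_{ik}$. Comparing skew-symmetric parts gives $\alpha_3=-19$. Finally, the infinitesimal character of $\V$ gives $\Omega_\fh=-240$, and \eqref{E:inf} gives $\Omega_{\fg'}=\frac32\Omega-30$. So $\tr\,p=\Omega_\fh-\Omega-\Omega_{\fg'}=-\frac52\Omega-210$, and $\alpha_4=-30$.
\end{proof}

For $a\in\Hom_G(E,\bbA)$ put $(\sz a)(u)=\sum_bT_b\,a(T_bu)$. Regard $a$ as a row vector. Since $\Omega=4$ on $E$, moving $\fg$ to the left gives
\begin{equation}\label{E:move}
a\sT=(\sz-4)a,\qquad a\Omega=(\Omega-2\sz+4)a .
\end{equation}
When these are substituted in Lemma \ref{L:p}, the constant terms cancel, and
\begin{equation}\label{E:ap}
ap=(-3\sz^2+4\sz+\tfrac12\Omega)a .
\end{equation}

\begin{lemma}\label{L:cubic}
We have $Y\wedge\phi(u)\doteq(\sz\psi)(u)$.
\end{lemma}

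\begin{proof}
The commutator $[u\otimes f,u\otimes f']$ lies in $\fg'$, because $S^2E\otimes\wedge^2J_0$ contains neither $\fg$ nor $\fm$. Hence, modulo $\fg'\fm+\fm$, the coefficients of $\phi(u)\otimes\phi(u)\otimes\phi(u)$ span a quotient of $S^3J_0$. By \eqref{E:F4} their span does not contain the $G'$-type $52$. So $(\phi(u)\circ\phi(u))\wedge\phi(u)=0$. Polarizing and contracting, we get
\begin{equation}\label{E:jordan}
Y\wedge\phi(u)+\sum_i\bigl(\phi(u)\circ\phi(e_i)+\phi(e_i)\circ\phi(u)\bigr)\wedge\phi(e_i)=0 .
\end{equation}

For $T\in\fg$ put $\eta_T(u,v)=Tu\times v+Tv\times u$. We have $\sum_iTe_i\times e_i=0$. Together with the identity $(x\times y)\times y=(x,y)y-(y,y)x$ and its polarization, this gives
\begin{equation}\label{E:eta}
\sum_i\eta_T(u,e_i)\times e_i=-6Tu-3Tu=-9Tu .
\end{equation}
In particular $\eta$ defines the summand $27$ of $\fg\otimes E$. By Lemma \ref{L:small}(i) there is a constant $\kappa$ such that
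\begin{equation}\label{E:27}
\phi(u)\circ\phi(v)+\phi(v)\circ\phi(u)=\tfrac27(u,v)Y+\kappa\sum_aT_a\,\phi(\eta_{T_a}(u,v)).
\end{equation}

Suppose that $\kappa=0$. Then $27\otimes26\subset S^2\fm$ vanishes on $\cO$. So a tensor in $\cR_2$ of this type lies in $\fg\fm$, and it is zero by Proposition \ref{P:casimir}(i). Thus $27\otimes26\subset\fg\fm$ vanishes on $\cO$ too. In other words, for $x\in\cO$ the map $x_\fm\colon E\to J_0$ kills every $\eta_{x_\fg}(u,v)$. But the symbol of $p$ in Lemma \ref{L:p} shows that $x_\fm$ is injective for generic $x$. This contradicts \eqref{E:eta}. Hence $\kappa\neq0$.

The symmetric part of $\phi(u)\wedge\phi(v)$ has coefficients in $\fg'$. By Corollary \ref{C:two}(i), its $14$-part has coefficients in $\fg\fg'$. Substitute \eqref{E:27} in \eqref{E:jordan} and use \eqref{E:eta}. We find that $\frac97Y\wedge\phi(u)-9\kappa(\sz\psi)(u)$ has coefficients in $U_{\leq2}(\fg)\fg'$. This space does not contain the $G$-type $7$, so the expression is zero.
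\end{proof}

\begin{prop}\label{P:psi}
For some $k$ we have $\Delta^k\psi\subset U'\fm$.
\end{prop}

\begin{proof}
Let $\cM=(U'+U'Y)\fm$. It is stable under multiplication by $U'$ on both sides, hence by $Z$. By \eqref{E:move}, $\sz$ preserves the maps with coefficients in $\cM$. We compute modulo such maps. By Lemma \ref{L:cubic}, $\sz\psi\equiv0$. The coefficients of $\sum_i\psi(e_i)m_{ij}$ lie in $\bbA^G_{\leq3}$, so $\psi p\equiv0$ by Lemma \ref{L:small}(ii). Now \eqref{E:ap} and \eqref{E:move} give
\[
\Omega\psi\equiv0,\qquad \psi\Omega\equiv4\psi .
\]
By a theorem of Kostant, see \cite[Theorem 2.5]{BG}, the $Z$-bimodule generated by $\psi$ is supported on the pairs $(\lambda,\lambda+\varepsilon)$, where $\varepsilon$ is a weight of $E$. On the support of the class of $\psi$ we therefore have $C(\lambda)=0$ and $C(\lambda+\varepsilon)=6$. So $\varepsilon\neq0$, and we may take $\varepsilon=(0,1,-1)$. Then $\lambda_2-\lambda_3=5$ and $\lambda_1^2=1$. Hence $\Delta(\lambda)=0$ on the support, and a power of $\Delta$ carries $\psi$ into $\cM$. Finally $\Delta\cM\subset U'\fm$ by Proposition \ref{P:Y}.
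\end{proof}

\begin{proof}[Proof of Proposition \ref{P:torsion}]
By the definition of $\cH'$,
\[
\V_{\leq n}\subset\cH'+U'\V_{\leq n-1}+Y\V_{\leq n-2}+\psi\V_{\leq n-2}.
\]
By Propositions \ref{P:Y} and \ref{P:psi}, a power of $\Delta$ carries the last two terms into $U'\V_{\leq n-1}$. The claim follows by induction on $n$.
\end{proof}

\section{The exceptional curve}\label{S:failure}

\subsection{}
We first find generators for a few isotypic parts of $\V$. Recall that $\fk'=\fsp_6\oplus\mathfrak{sl}_2$. Put
\[
h_0=Y(J^+)v_0,\qquad h_1=\fm_3v_0,\qquad h_2=\psi(E_3\otimes\fsp_6)v_0 .
\]
These have types $1\otimes J^+$, $E_3\otimes J^-$ and $E_3\otimes\fsp_6$.

\begin{lemma}\label{L:generators}
\begin{enumerate}[(i)]
\item $\V^K=U'v_0+U'h_0$ and $\V[E_3]=U'h_1+U'h_2$.
\item $\V[J^+]=U(\fg)\fm_4v_0+U(\fg)h_0$, $\V[J^-]=U(\fg)h_1$ and $\V[\fsp_6]=U(\fg)h_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
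We work in $\bar R=R/(\fp')$. For $f\in J_0$ let $x_f=\sum_i(e_i\otimes f)\,e_i$, an octonion with coefficients in $\bar R$. It has values in $E_4$ if $f\in J^+$, and in $E_3$ if $f\in J^-$. By Corollary \ref{C:two}(ii), the real and imaginary parts of $x_fx_{f'}$ are non-zero multiples of the coefficients of $Y$ at $f\circ f'$ and of $\psi$ at $f\wedge f'$. The type $E_3\otimes\mathfrak{sl}_2$ does not occur in $\bar R_2$. Indeed, it would be jointly harmonic, and $c'(\mathfrak{sl}_2)=4\neq8$.

By Lemma \ref{L:E8}(i), the $\SU_{2,l}$-invariants of $\bar R$ come from $S(\fm_4\oplus\fm_3)$. By the first fundamental theorem for $\SL_2$, they are generated by $\fm_3$ and the coefficients of $x_fx_{f'}$ with $f,f'\in J^+$. Since $J^-\circ J^-=J^+$ and $J^-\wedge J^-=\fk'$, they are generated by $\fm_3$ alone. By the first fundamental theorem for $\SO_3$, the space $\bar R^K\oplus\bar R[E_3]$ is then spanned by the coefficients of products of the quaternions $x_f$ with $f\in J^-=\bbC^6\otimes\bbC^2$.

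The coefficients of a product of two such quaternions are killed by $\mathfrak{sl}_2$. So the product is skew-symmetric in its two indices from $\bbC^2$. By associativity, a product of three is skew-symmetric in three such indices, and it is zero. Thus $\bar R^K\oplus\bar R[E_3]$ is spanned by the symbols of $v_0,h_0,h_1,h_2$. This proves (i).

A type $\sigma\otimes J^+$, $\sigma\otimes J^-$ or $\sigma\otimes\fsp_6$ of $\cH$ in degree $n$ satisfies $c(\sigma)+3n\leq6$, $5$ or $8$, respectively. The case $n=1$ gives $\fm_4$ and $\fm_3$. If $n=2$ and equality holds, the tensor is jointly harmonic and $\sigma$ is $1$ or $E_3$, so it is accounted for by $h_0$ or $h_2$. The only other possibility is $1\otimes\fsp_6$ in degree $2$. It does not occur, because $R_2^K$ is spanned by $h_0$ and $S^2\fp'$, and the $\mathfrak{sl}_2$-invariants of $S^2\fp'$ are $1+90$.
\end{proof}

\begin{lemma}\label{L:broer}
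The symbols of $z_4,z_8$ generate $\Hom_{K'}(J^+,S(\fp'))$ over $S(\fp')^{K'}$, and $J^-$ does not occur in $S(\fp')$. The symbol of $\omega$ generates $\Hom_K(E_4,S(\fp))$ over $S(\fp)^K$, and $E_3$ does not occur in $S(\fp)$.
\end{lemma}

\begin{proof}
Let $\fa\subset\fp'$ be a split Cartan subalgebra, with Weyl group $W$. The vectors in $J_0$ fixed by the centralizer of $\fa$ in $K'$ form the zero weight space $J_0^\fa\subset J^+$. Consider the restriction maps
\[
\Hom_{G'}(J_0,S(\fg'))\to\Hom_{K'}(J_0,S(\fp'))\to\Hom_W(J_0^\fa,S(\fa)).
\]
The second is injective. By \cite{Br}, the composite is bijective for any representation of the adjoint group in which twice a root is not a weight. This applies to $J_0$, and gives the claim. The proof for $E$ is the same.
\end{proof}

For $a\in\cL$ we have $\Delta a\subset U'$, and $\V$ is torsion free. So the lemma gives $a(J^-)v_0=0$. Taking the basis $f_j$ adapted to $J^\pm$, we get
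\begin{equation}\label{E:Bv}
\sum_{f_j\in J^+}b(f_j)a(f_j)v_0=B(b,a)v_0\qquad(a,b\in\cL).
\end{equation}

\subsection{Proof of Theorem \ref{T:spherical}}
Put $\Theta=\Theta(S_\lambda)$. It is a quotient of $\V^K$, and we denote images in it by a bar. Since $\V^{K'}\cong P(1)$, we have $\Theta^{K'}=\bbC\bar v_0\neq0$. By Lemma \ref{L:generators}, $\Theta$ is generated by $\bar v_0$ and $\bar h_0$. If $\Delta(\lambda)\neq0$, it is generated by $\bar v_0$, by Proposition \ref{P:Y}, and we are done. So assume that $\lambda_1=1$, and put $r=\lambda_2-\lambda_3$.

\smallskip
\noindent\underline{The spherical quotient}: By Lemma \ref{L:PRV}, $B(z_4,z_4)$ vanishes at $\lambda$ only if $r\in\{\pm1,\pm5,\pm7\}$. Then $\lambda$ is conjugate to $(1,0,-1)$, $(1,2,-3)$ or $(1,3,-4)$. At these points $D(Y,z_4)=D(Y,w)$ vanishes, and hence so does $B(z_4,Y)$. Thus in all cases there is $a\in Y+\bbC z_4$ such that $B(z_4,a)$ vanishes at $\lambda$. By Proposition \ref{P:Y}, $B(z_8,a)$ vanishes there too. By Lemma \ref{L:broer} and \eqref{E:Bv}, the submodule of $\Theta$ generated by the image of $a(J^+)v_0$ has no spherical vector. The quotient by this submodule is non-zero and is generated by $\bar v_0$. So $S^+_\Lambda$ is a quotient of $\Theta$, with multiplicity one.

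\smallskip
\noindent\underline{Other quotients}: Any other irreducible quotient factors through $Q=\Theta/U'\bar v_0$. Lemma \ref{L:generators}(ii) gives a surjection
\[
P(E_4)\oplus P(1)\to\Hom_{K'}(J^+,\V).
\]
By Lemma \ref{L:broer}, the $K$-invariants of the source have two generators over $Z$, which map to $wv_0$ and $Yv_0$. Since $z_4=w+\ell Y$, the type $J^+$ occurs at most once in $Q$. It generates $Q$. So $Q$ is zero or has a unique irreducible quotient.

The vectors $wv_0$ and $Yv_0$ are independent over $Z$, by \eqref{E:Bv} and because $D(Y,w)\neq0$. So the kernel of the surjection has no $K$-fixed vector, and every homomorphism $\varphi\colon P(E_4)\oplus P(1)\to S_\lambda$ kills it. Let $s_0\in S_\lambda$ be the spherical vector. By Lemma \ref{L:broer}, $\varphi$ is given on the generators by $e\mapsto x\,\omega(e)s_0$ and $1\mapsto ys_0$, with arbitrary $x,y\in\bbC$. Rescaling $x$ and using Lemma \ref{L:PRV}, we have
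\[
\varphi(Yv_0)=ys_0,\qquad \varphi(z_4v_0)=\bigl(x\delta(\lambda)+y\ell(\lambda)\bigr)s_0 .
\]
The $J^+$-part of $U'v_0$ is generated over $Z$ by $z_4v_0$ and $\Delta Yv_0$. Hence $Q\neq0$ if and only if some $\varphi$ kills $z_4v_0$ but not $Yv_0$. This happens if and only if $\delta(\lambda)\neq0$ or $\ell(\lambda)=0$.

It remains to find $\ell$ on the curve $\delta=0$. For $a\in\cL$, the map $e_i\mapsto\sum_jm_{ij}a(f_j)$ lies in $Z\omega$, by Lemma \ref{L:small}(i). So $B(w,a)\in\delta Z$, and $B(z_4,z_4)\equiv\ell^2B(Y,Y)$ modulo $\delta$. Parametrize the curve by the line $\lambda_2-\lambda_3=1$, with $\lambda_1$ now a variable. There Lemma \ref{L:PRV} and \eqref{E:inf} give
\[
\ell^2B(Y,Y)\doteq(\lambda_1^2-1)^2(\lambda_1^2-9)(\lambda_1^2-49).
\]
The degrees of $\ell$ and $B(Y,Y)$ are at most $2$ and $4$, so $\ell\doteq\lambda_1^2-1$ on this line. Up to conjugacy, the common zeros of $\delta$ and $\Delta$ are $(1,0,-1)$ and $(3,-1,-2)$. So $\ell$ vanishes at the first of these and not at the second, which is conjugate to $\rho$. Thus, on the curve $\Delta=0$, we have $Q=0$ only for the trivial representation. \qed

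\subsection{Proof of Theorem \ref{T:converse}}
Let $\Gamma$ be the set of infinitesimal characters of irreducible modules $\pi$ which contain $E_3$ and for which $\Theta(\pi)$ has two non-isomorphic irreducible quotients. We show that $\Gamma$ is Zariski closed, and that it contains infinitely many points of the irreducible curve $\Delta=0$.

\smallskip
Let $\fa\subset\fp$ be a split Cartan subalgebra, with centralizer $M$ in $K$. The restriction of $E_3$ to $M$ is a sum of three distinct characters, permuted transitively by the Weyl group. Hence $\cE=\cE(E_3)$ embeds in the commutative algebra $S(\fa)\otimes\End_M(E_3)$, and $\mathrm{gr}\,\cE=(S(\fp)\otimes\End E_3)^K$ embeds in $S(\fa)$. So $\cE$ is a commutative domain, finite over $Z$. For a character $\chi$ of $\cE$ let $\pi_\chi$ be the corresponding irreducible module. By Lemma \ref{L:generators}, $\Theta(\pi_\chi)$ is generated by the images of $h_1$ and $h_2$, and it contains each of $J^-$ and $\fsp_6$ at most once. So it has two irreducible quotients if and only if neither image generates it.

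If $h_2=0$ then $\Gamma$ is empty, hence closed. Otherwise both modules $\cE h_i$ are free, since they are torsion free over $Z$. By Lemma \ref{L:generators}(ii), both $h_i$ then have non-zero image in every $\Theta(\pi_\chi)$. The condition on $\chi$ becomes that it vanishes on the two ideals
\[
\{e\in\cE: eh_1\subset U'h_2\},\qquad \{e\in\cE: eh_2\subset U'h_1\}.
\]
This is a closed condition. Since $\cE$ is finite over $Z$, the set $\Gamma$ is closed.

\smallskip
Now let $\lambda_1=1$, and let $r=\lambda_2-\lambda_3>3$ be irrational. Put $\varepsilon=(0,1,-1)$. By \eqref{E:inf}, $\lambda+\varepsilon$ matches $\Lambda+(1,0,0,0)$. Let $\pi$ and $\pi^\pm$ be the summands of $E\otimes S_\lambda$ and $J_0\otimes S^\pm_\Lambda$ with these infinitesimal characters. The extremal weights $\varepsilon$ and $(1,0,0,0)$ are orthogonal to all integral roots of $\lambda$ and $\Lambda$. So the two translation functors are equivalences of categories \cite[Theorem 4.1]{BG}. Hence $\pi$ and $\pi^\pm$ are irreducible, and $\pi^+\not\cong\pi^-$.

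The weights $\lambda$ and $\varepsilon$ lie in the same closed chamber. So $S_\lambda$ is the Langlands submodule of a principal series $I(\lambda)$, induced from a Borel subgroup for which $\varepsilon$ is a quotient of $E$. The resulting map from $E\otimes I(\lambda)$ to a principal series with infinitesimal character $\lambda+\varepsilon$ is non-zero on $E_3\otimes s_0$. Indeed, $E_3$ contains $e+\theta e$ for a vector $e$ of weight $\varepsilon$. Hence $\pi$ contains $E_3$.

Let $g^\pm\colon\V\to S_\lambda\otimes S^\pm_\Lambda$ be the surjections given by Theorem \ref{T:spherical}. The formula
\[
v\mapsto\sum_{i,j}e_i\otimes f_j\otimes g^\pm(m_{ij}v)
\]
defines homomorphisms $\V\to(E\otimes S_\lambda)\otimes(J_0\otimes S_\Lambda^\pm)$. Project the first factor onto $\pi$. By the matching of infinitesimal characters, the image lies in $\pi\otimes\pi^\pm$. Suppose that it is zero. Replace $v$ by $m_{kj}v$, take the coefficient of $f_j$, and sum over $j$. It follows that the endomorphism $p$ of $E\otimes S_\lambda$ is zero on $\pi$. But $\sT$ acts on $\pi$ by $(r-5)/3$, and $\Omega$ acts on $S_\lambda$ by $(r^2-25)/6$. By Lemma \ref{L:p}, $p$ acts on $\pi$ by
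\[
-\tfrac14(r+5)(r+7)\neq0 .
\]
So both $\pi\otimes\pi^+$ and $\pi\otimes\pi^-$ are quotients of $\V$, and $\lambda+\varepsilon\in\Gamma$. Since $\Delta(\lambda+\varepsilon)=0$, this completes the proof. \qed

\begin{thebibliography}{Sa26b}

\bibitem[BG]{BG} J. Bernstein and S. Gelfand, {\em Tensor products of finite and infinite dimensional representations of semisimple Lie algebras.} Compositio Math. {\bf 41} (1980), 245--285.

\bibitem[Br]{Br} A. Broer, {\em The sum of generalized exponents and Chevalley's restriction theorem for modules of covariants.} Indag. Math. {\bf 6} (1995), 385--396.

\bibitem[BK]{BK} R. Brylinski and B. Kostant, {\em Minimal representations of $E_6$, $E_7$, and $E_8$ and the generalized Capelli identity.} Proc. Natl. Acad. Sci. USA {\bf 91} (1994), 2469--2472.

\bibitem[GS]{GS} W. T. Gan and G. Savin, {\em Howe duality and dichotomy for exceptional theta correspondences.} Invent. Math. {\bf 232} (2023), 1--78.

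\bibitem[Ho]{Ho} R. Howe, {\em Transcending classical invariant theory.} J. Amer. Math. Soc. {\bf 2} (1989), 535--552.

\bibitem[HPS]{HPS} J.-S. Huang, P. Pand\v{z}i\'{c} and G. Savin, {\em New dual pair correspondences.} Duke Math. J. {\bf 82} (1996), 447--471.

\bibitem[Ko]{Ko} B. Kostant, {\em Lie group representations on polynomial rings.} Amer. J. Math. {\bf 85} (1963), 327--404.

\bibitem[Li]{Li} J.-S. Li, {\em The correspondences of infinitesimal characters for reductive dual pairs in simple Lie groups.} Duke Math. J. {\bf 97} (1999), 347--377.

\bibitem[LS19]{LS19} H. Y. Loke and G. Savin, {\em Duality for spherical representations in exceptional theta correspondences.} Trans. Amer. Math. Soc. {\bf 371} (2019), 6359--6375.

\bibitem[LS26]{LS26} H. Y. Loke and G. Savin, {\em A finiteness result for split exceptional dual pairs.} arXiv:2610.38222.

\bibitem[PRV]{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, {\em Representations of complex semi-simple Lie groups and Lie algebras.} Ann. of Math. {\bf 85} (1967), 383--429.

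\bibitem[Sa26a]{Sa26a} G. Savin, {\em Long-root $\SL_2$ dual pairs in split exceptional groups: Joint compact types and theta correspondence.} arXiv:2611.08716.

\bibitem[Sa26b]{Sa26b} G. Savin, {\em The split exceptional theta correspondence for $\mathrm{PGL}_2\times F_4$.} arXiv:2611.36739.

\bibitem[Wa]{Wa} N. Wallach, {\em Real Reductive Groups I.} Pure and Applied Mathematics {\bf 132}, Academic Press (1988).

\bibitem[We]{We} H. Weyl, {\em The Classical Groups.} Princeton University Press (1946).

\end{thebibliography}
\end{document}
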